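\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}
\def\g{\mathfrak g}
\def\fc{\mathfrak c}
\def\fk{\mathfrak k}
\def\fn{\mathfrak n}
\def\fq{\mathfrak q}
\def\ft{\mathfrak t}
\def\CC{\mathbb C}
\def\QQ{\mathbb Q}
\def\ZZ{\mathbb Z}
\def\GG{\mathbb G}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cF{\mathcal F}
\def\cJ{\mathcal J}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\def\cW{\mathcal W}
\def\tL{\widetilde{\mathcal L}}
\def\tS{\widetilde{\mathcal S}}
\def\ot{\otimes}

\begin{document}

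\title[Quantum representations in higher rank]
{Non-commutative invariant theory and the density of quantum representations of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 57K16, 57K20, 17B37, 16S32}
\keywords{quantum groups, mapping class groups, invariant theory, Weyl algebras, trivalent graphs.}

\begin{abstract}
We determine the irreducible constituents and the Zariski closure of the
Witten--Reshetikhin--Turaev representation of the mapping class group, for every simple Lie algebra,
every closed surface of genus at least three, and every root of unity of sufficiently large prime order.
The only operators commuting with the representation come from symmetries of the Dynkin diagram.
The image is Zariski dense in the product of the projective linear groups of the distinct constituents,
and this holds already for the subgroup generated by twists about separating curves.
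Thus the theorems of Roberts and of Larsen and Wang for $\mathfrak{sl}_2$ extend to all Lie types at large primes.
The proof rests on a first fundamental theorem of invariant theory for the Weyl algebra on copies of
the adjoint module: commutators of trivalent trees of low degree generate all invariants,
up to denominators which generate the unit left ideal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}{\ }

\noindent{1.1.}
We determine the images of the quantum representations of mapping class groups of closed surfaces,
in all Lie types, at roots of unity of large prime order.
The method is to degenerate the algebra of operators on the representation space to a non-commutative
algebra of invariants, and to prove a first fundamental theorem (FFT) for the latter.

\medskip
\noindent{1.2.}
A simple Lie algebra $\g$ and a suitable root of unity $\zeta$ give rise to a modular category.
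This in turn gives a finite dimensional projective representation $V$ of the mapping class group
of each closed oriented surface \cite{T}.
These representations compute the Witten--Reshetikhin--Turaev invariants of $3$-manifolds,
and describe the monodromy of conformal blocks.
Two basic problems about $V$ are to decompose it into irreducibles and to find the closure of its image.

\medskip
\noindent{1.3.}
For $\g=\mathfrak{sl}_2$, Roberts \cite{R} proved irreducibility at prime levels, and Larsen and Wang
\cite{LW} proved density for the ${\rm SO}(3)$ theory at these levels.
Korinman \cite{Ko} treated some composite levels, and Koberda and Santharoubane \cite{KS} treated
surfaces with boundary.

In higher rank, density is known for the braid group representations attached to the natural module of
$\mathfrak{sl}_n$ \cite{FLW}.
For closed surfaces, Andersen and Fjelstad \cite{AF} gave a criterion for reducibility.
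Recent work on general modular categories establishes complete reducibility \cite{G},
and studies cases where the image is finite \cite{LR} or the Torelli group acts trivially \cite{CNW}.
To our knowledge, neither problem has been solved for an infinite set of levels
when the rank is at least two and the genus is at least three.

Roberts' argument does not extend.
It uses the fact that the eigenvalue of a Dehn twist determines the colour of the curve.
If $\zeta$ has order $p$, a twist has at most $p$ eigenvalues, whereas the number of colours grows like
$p^{\,{\rm rank}\,\g}$. Moreover, the colours of a pants decomposition no longer determine a vector.

\medskip
\noindent{1.4.}
Fix $\g$ and a genus $g\ge3$, and let $\Gamma$ be the automorphism group of the Dynkin diagram.
We use the theory whose colours lie in the root lattice, which is the ${\rm SO}(3)$ theory for
$\mathfrak{sl}_2$.
Let $\cK$ be the Johnson kernel, the group generated by Dehn twists about separating curves.
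For $\zeta$ of sufficiently large prime order we prove the following.
\begin{enumerate}[(i)]
\item The operators on $V$ which commute with $\cK$ are the linear combinations of elements of $\Gamma$
(Theorem \ref{thm:commutant}).
Thus $V$ is irreducible in types $A_1$, $B_n$, $C_n$, $E_7$, $E_8$, $F_4$ and $G_2$.
It has three distinct constituents in type $D_4$, one of them occurring twice,
and two constituents in the remaining types.
\item The image of $\cK$, and hence that of the mapping class group, is Zariski dense in the product of the
projective linear groups of the distinct constituents (Theorem \ref{thm:density}).
In the unitary case it is dense in the product of the projective unitary groups.
\end{enumerate}
The lower bound on the prime depends on $\g$ and $g$, and we do not make it explicit.
Small primes, composite orders and genus two are not covered.

Both results are deduced from the following one.
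\begin{enumerate}[(i)]
\setcounter{enumi}{2}
\item Let $\cW$ be the algebra of ${\rm Aut}(\g)$-invariant differential operators on $\g^g$.
Start from the moment map ideal and one quartic invariant, and form the subalgebra $\cA$ obtained by taking
commutators with the standard quadratic and cubic invariants.
For every $f\in\cW$, the elements $a\in\cA$ with $af\in\cA$ generate $\cW$ as a left ideal
(Theorem \ref{FFT}).
\end{enumerate}

\medskip
\noindent{1.5.}
The idea behind (iii) comes from the work of Hu and Zhang \cite{HZ} on braided symmetric algebras for
${\rm U}_q(G_2)$.
They describe the invariants by trivalent trees, and show that commutators of quadratic and cubic
invariants produce the trees of higher degree.
A non-commutative algebra of invariants can therefore need fewer generators than its classical limit.
This is what our problem requires, since Dehn twists supply only the quadratic Casimir operator of a curve.

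In \cite{HZ}, cycles are removed from graphs by a skein relation special to $G_2$.
We remove them instead by inverting a Gram determinant of trees.
We then show that the conjugates of this determinant leave no room for a non-zero torsion module.
This step uses the geometry of pairs of elements of $\g$.

To pass from (iii) to (i), we rescale ribbon graphs on the surface by powers of $\sqrt{\zeta-1}$.
They span a $p$-adic lattice of operators, whose reduction is governed by $\cW$.
The quadratic, cubic and quartic invariants are the leading terms of general mapping classes,
elements of the Torelli group and separating twists respectively.
Finitely many identities in $\cW$, together with Nakayama's lemma, then give (i).
Result (ii) follows by applying (i) to $\g\oplus\g$.

\medskip
\noindent{1.6.}
Several other ingredients have precedents.
Habiro and Massuyeau \cite{HM} related the Torelli group to the same Weyl algebra through the LMO invariant.
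Tsuji \cite{Ts} expressed logarithms of Dehn twists in completed Kauffman bracket skein algebras.
Integral structures at prime level were developed in \cite{CL, GM}, and division of skeins by powers of
$\zeta-1$ appears in \cite{GM}.
Lemma \ref{lem:conormal} is a form of a classical argument on the transverse order of distributions,
cf.\ \cite{HC}.
The deduction of density from a tensor square is Larsen's alternative \cite{Ka}.

\medskip
Throughout, $g\ge3$. A prime is \emph{large} if it exceeds a bound depending only on $\g$, $g$ and the
finitely many rational data under discussion.

\section{Background material}

We allow $\g$ to be a direct sum of copies of one simple Lie algebra.
Let $(\ ,\ )$ be the invariant form for which short roots have squared length $2$.
It is a rational multiple of the Killing form, and we use it to identify $\g$ with $\g^*$.
Let $G$ be the adjoint group and put $\GG={\rm Aut}(\g)=G\rtimes\Gamma$.
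A Chevalley basis gives forms of these objects over $\QQ$, and over $\ZZ_p$ for large $p$.

\subsection{Quantum representations}

Let $p$ be a large prime, $R=\ZZ_p[[h]]$ and $q=1+h$.
Let ${\rm U}$ be the divided power form of ${\rm U}_q(\g)$ over $R$.
The ${\rm U}$-modules of type ${\bf 1}$ which are free of finite rank over $R$, and have weights in the root
lattice, form a ribbon category with an action of $\Gamma$.

Let $P$ be the set of dominant weights $\lambda$ in the root lattice with
$\langle\lambda+\rho,\alpha^\vee\rangle<p$ for all roots $\alpha$.
The Weyl modules $X_\lambda$ with $\lambda\in P$ are tilting.
Denote by $\mathscr T$ the full subcategory of direct sums of their tensor products.
Its objects are tilting, so its morphism spaces commute with base change \cite{APW, Kn}.
It contains a deformation $X$ of the adjoint module.
In particular, every $G$-invariant tensor in $\g^{\ot n}$ over $\ZZ_p$ lifts to an invariant of $X^{\ot n}$.

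Fix an isomorphism $\overline{\QQ}_p\simeq\CC$ and a primitive $p$-th root of unity $\zeta$.
Setting $q=\zeta$ in $\mathscr T$ and discarding negligible morphisms gives a modular category, whose simple
objects are indexed by $P$ \cite{AP, Le}.
Let $V$ be the space it assigns to a closed oriented surface $\Sigma$ of genus $g$.
A mapping class $\phi$ acts on $V$ by an operator $Z(\phi)$, defined up to a scalar.
The space $V$ is spanned by ribbon graphs in a handlebody.
The group $\Gamma$ acts by changing their colours, and commutes with every $Z(\phi)$.
We use the following standard facts \cite{T, BHMV}.
\begin{enumerate}[(T1)]
\item A coloured ribbon graph $s$ in $\Sigma\times[0,1]$ defines an operator $Z(s)$, and these operators span
$\End(V)$. The assignment is $\Gamma$-equivariant, takes stacking to composition, and satisfies
$Z(\phi s)=Z(\phi)Z(s)Z(\phi)^{-1}$.
\item For each Heegaard embedding $\Sigma\subset S^3$ there are $v\in V$ and $v'\in V^*$ such that
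$\langle v',Z(s)v\rangle$ is the Reshetikhin--Turaev invariant of $s\subset S^3$.
\item A simple closed curve $\gamma$ determines orthogonal idempotents $e^\gamma_\lambda$, $\lambda\in P$,
with sum $1$. A graph in the annulus around $\gamma$ acts on $e^\gamma_\lambda V$ by the same scalar as on a
strand of colour $X_\lambda$ threaded through the annulus.
For the core coloured by $Y$, this scalar is the character of $Y$ evaluated at
$e^\nu\mapsto\zeta^{2(\nu,\lambda+\rho)}$. Up to a scalar, the Dehn twist acts by
\[
t_\gamma=\sum_{\lambda\in P}\zeta^{(\lambda,\lambda+2\rho)}e^\gamma_\lambda .
\]
\end{enumerate}
To pass from commutants to irreducibility we also need the following.
\begin{enumerate}[(T1)]
\setcounter{enumi}{3}
\item The projective representation $V$ is completely reducible.
\end{enumerate}
This is clear when the category is unitary, and is a theorem of Godfard \cite{G} in general.

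\subsection{The moduli algebra}

Let $\Sigma^\circ$ be $\Sigma$ with an open disc removed, with a base point on its boundary.
Consider ribbon graphs in $\Sigma^\circ\times[0,1]$ whose free ends lie over the base point and are labelled
by vectors. Modulo the skein relations over the fraction field of $R$, they form an algebra under stacking.
Let $\cL$ be the $R$-span of the graphs defined over $R$.
This is the moduli algebra of \cite{AGS}.
It is a ${\rm U}$-module algebra, with commuting actions of $\Gamma$ and of the mapping class group of
$\Sigma^\circ$.
The same construction for an annulus gives the quantised coordinate ring $\cF$ of $G$, with its braided
multiplication.

The following properties are established in \cite{BFR, BBJ} over a field.
They hold over $R$, because the exchange relations and the reduction of a graph to normal form involve only
braidings, twists and dualities. For the integral form $\cF$ see \cite{Lz}.
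\begin{enumerate}[(L1)]
\item $\cF$ is free over $R$, and $\cF/h\cF=\ZZ_p[G]$.
Threading a strand of colour $Y$ through the annulus gives the algebra homomorphism
$\cF\to\End_R(Y)$, $f\mapsto(f\ot{\rm id})(\mathscr R_{21}\mathscr R)$, where $\mathscr R$ is the universal
$R$-matrix. For trivial $Y$ this is the counit, whose kernel we denote by $I$.
\item A based simple loop $\gamma$, oriented according to the order of its two ends, gives an equivariant
algebra homomorphism $j_\gamma:\cF\to\cL$, and $\phi\circ j_\gamma=j_{\phi\gamma}$.
Let $\gamma_1,\dots,\gamma_{2g}$ be standard generators of $\pi_1(\Sigma^\circ)$, and write
$j_k=j_{\gamma_k}$. The ordered product $j_1\cdots j_{2g}:\cF^{\ot 2g}\to\cL$ is bijective, and
$j_k(\cF)j_l(\cF)=j_l(\cF)j_k(\cF)$.
\item $\cL/h\cL$ is the coordinate ring of $\Hom(\pi_1(\Sigma^\circ),G)=G^{2g}$, and $j_\gamma$ reduces to
pull-back by the holonomy along $\gamma$.
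The commutator divided by $h$ induces the Poisson bracket of Fock and Rosly \cite{FR}.
At the trivial homomorphism its bivector is $\omega\ot(\ ,\ )$, where $\omega$ is a fixed non-zero rational
multiple of the intersection form on $H=H_1(\Sigma,\QQ)$.
\end{enumerate}

Define $\epsilon:\cL\to R$ as the product of the $2g$ counits in (L2).
Choose the Heegaard embedding so that, in each handle, the upper of the two loops in the ordered product
bounds a disc above $\Sigma$ and the lower one bounds a disc below it.
The loops are then unknotted and unlinked.
Hence $\epsilon(s)$ is the invariant of $s\subset S^3$ for every closed ribbon graph $s$.

\section{Invariant theory of the Weyl algebra}\label{sect:inv}

In this section we work over $\CC$.
All objects are defined over $\QQ$, and the main result descends to $\QQ$ by linear algebra.

\subsection{Elementary invariants}

Let $W$ be the Weyl algebra generated by $H\ot\g$, with relations
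\[
[u\ot\xi,\,v\ot\eta]=\omega(u,v)(\xi,\eta).
\]
We regard each $u\in H$ as a $\g$-valued variable, and write $(u,\xi)$ for $u\ot\xi$.
Choose a symplectic basis $x_i,y_i$, one pair for each handle, with $\omega(y_i,x_j)=\delta_{ij}$.
Then $W$ is the algebra of differential operators on $\g^g$, with coordinates $x_i$ and gradients $y_i$.
Polynomial expressions in the variables are identified with elements of $W$ by symmetrisation, which is
equivariant for $\GG\times{\rm Sp}(H)$.

Put $\cW=W^{\GG}$. Let $\mu_i=[x_i,y_i]$, the bracket being that of $\g$, and let $\mu=\sum_i\mu_i$.
The elements $(\mu,\xi)$ are the vector fields of the adjoint action.
Thus $\cJ=\big(W(\mu,\g)\big)^{\GG}$ is a two-sided ideal of $\cW$.
The \emph{elementary invariants} are the trees
\[
\Phi(u,v)=(u,v),\qquad \Psi(u,v,w)=([u,v],w),\qquad \Upsilon(u,v)=([u,v],[u,v]).
\]
Commutators with the $\Phi$'s give the action of $\mathfrak{sp}(H)$.
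Up to an additive constant, $\Upsilon(x_1,y_1)$ is the Casimir element $\sum_a(\mu_1,e_a)(\mu_1,e^a)$,
where $e_a$ and $e^a$ are dual bases of $\g$.

\begin{definition}
Let $\cA$ be the smallest unital subalgebra of $\cW$ which contains $\cJ$ and $\Upsilon(x_1,y_1)$, and is
stable under $\ad\Phi(u,v)$ and $\ad\Psi(u,v,w)$ for all $u,v,w\in H$.
\end{definition}

The algebra $\cA$ is stable under ${\rm Sp}(H)$.
It therefore contains $\Upsilon(u,v)$ whenever $\omega(u,v)\ne0$, and so for all $u$ and $v$.
Let $H''$ be the span of the $x_k$ and $y_k$ with $k\ge3$.

\begin{lemma}\label{lem:trees}
Let $i,j,k$ be distinct, and let $t$ be a Lie polynomial in $x_i,x_j$.
\begin{enumerate}
\item $\cA$ is stable under $\ad(t,y_k)$ and under the automorphism $\exp\ad(t,y_k)$.
This automorphism sends $x_k$ to $x_k+t$, and fixes $\mu$ and the other $x$'s.
\item Let $s$ be a Lie monomial of degree at least $3$ in $x_1,x_2$.
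Then $(s,u)\in\cA$ for all $u\in H''$, and $(s,s')\in\cA$ for all Lie polynomials $s'$ in $x_1,x_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The element $\Psi(x_i,x_k,y_k)$ is the divergence free vector field which moves $x_k$ in the direction
$[x_i,x_k]$. Hence
\begin{equation}\label{eq:comm}
[\Psi(x_i,x_k,y_k),(t,u)]=-([x_i,t],u)\qquad\text{for $u=x_k$ and $u=y_k$},
\end{equation}
and the same holds with $x_j$ in place of $x_i$.
The derivations preserving $\cA$ form a Lie algebra, which contains $\ad(x_i,y_k)$ and $\ad(x_j,y_k)$.
By \eqref{eq:comm} it contains every $\ad(t,y_k)$.
These derivations are locally nilpotent, and (1) follows.

Polarising $\Upsilon(x_1,x_2+x_3)$ shows that $([x_1,[x_1,x_2]],x_3)\in\cA$.
The same holds with $x_1$ and $x_2$ exchanged.
By \eqref{eq:comm}, $(s,x_3)\in\cA$ for all $s$ as in (2).
Now apply ${\rm Sp}(H'')$ for the first assertion, and $\ad(s',y_3)$ for the second.
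\end{proof}

\subsection{The first fundamental theorem}

\begin{theorem}[FFT]\label{FFT}
For every $f\in\cW$ there are finitely many $a_i\in\cA$ and $r_i\in\cW$ such that
\[
a_if\in\cA\quad\text{for all $i$},\qquad \sum_i r_ia_i=1 .
\]
\end{theorem}

The proof occupies the rest of this section. We first find one denominator.

\begin{proposition}\label{prop:birational}
There is a non-zero $\Delta\in\cA\cap\CC[x_1,x_2]$ such that, for each $f\in\cW$, we have
$\Delta^mf\in\cA$ for some $m$.
\end{proposition}
\begin{proof}
The Lie algebra $\g$ is perfect and is generated by two elements.
So there are Lie monomials $s_1,\dots,s_d$ of degree at least $3$ in $x_1,x_2$, with $d=\dim\g$, whose values
at some pair form a basis of $\g$.
Put $\Delta=\det(s_a,s_b)$, which lies in $\cA$ by Lemma \ref{lem:trees}.
Since $\ad\Delta$ is locally nilpotent, $\cA_\Delta=\bigcup_m\Delta^{-m}\cA$ is a subalgebra of the Ore
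localisation $\cW_\Delta$. We must show that the two are equal.

Let $O\subset\g^2$ be the open set $\Delta\ne0$, and let $B$ be the variety of bases of $\g$.
The quotient $B/\GG$ is the ${\rm GL}_d$-orbit of Lie brackets on $\CC^d$ isomorphic to $\g$.
In the affine variety of Lie brackets with non-degenerate Killing form, all orbits have dimension $d^2-d$,
and so all are closed.
Hence $\CC[B]^{\GG}$ is generated by the structure constants and the inverse of the Gram determinant.
The graph of $(s_1,\dots,s_d)$ is a closed equivariant embedding $O\to B\times\g^2$.
It follows that $\CC[O]^{\GG}$ is generated by $\Delta^{-1}$ and the coordinates of $x_1$, $x_2$ and the
$[s_a,s_b]$ in the basis $s_1,\dots,s_d$.
These lie in $\cA_\Delta$, by Cramer's rule and Lemma \ref{lem:trees}.

The algebra $W_\Delta$ is a free left $\CC[O]$-module on the ordered monomials in the invariants $(s_a,u)$,
where $u$ runs through $y_1$, $y_2$ and a basis of $H''$.
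An invariant element has invariant coefficients.
By Lemma \ref{lem:trees}, $\cA_\Delta$ therefore contains all invariants not involving $y_1$ and $y_2$.
For $i=1,2$, the commutator $[\Phi(y_i,y_3),(s_a,x_3)]\in\cA$ is the sum of $(s_a,y_i)$ and such an invariant.
Thus $(s_a,y_i)\in\cA_\Delta$, and $\cA_\Delta=\cW_\Delta$.
\end{proof}

\subsection{Supports of left ideals}

For a left ideal $L$ of $W$, let $S(L)\subset\g^2$ be the zero set of $L\cap\CC[x_1,x_2]$.
If $L$ is stable under ${\rm Sp}(H)$, then any linearly independent $u,v\in H$ with $\omega(u,v)=0$ give the
same set in place of $x_1,x_2$.

\begin{lemma}\label{lem:conormal}
Let $L$ be stable under ${\rm Sp}(H)$.
If $(w_1,w_2)\in\g^2$ is conormal to $S(L)$ at a smooth point, then $w_1$ and $w_2$ span an isotropic
subspace of $\g$.
\end{lemma}
\begin{proof}
Let $f\in\CC[x_1,x_2]$ vanish on $S(L)$, so that $f^m\in L$ for some $m$.
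Let $y$ be a linear combination of $y_1$ and $y_2$, and let $\nabla$ be the corresponding gradient.
Put $\Box=\Phi(y,y)$ and $e=(\nabla f,\nabla f)$.
It suffices to show that a power of $e$ lies in $L$.

Suppose not. The elements of $W/L$ killed by a power of $e$ form a submodule.
On the quotient $e$ acts injectively, and the image $v$ of $1$ is non-zero.
For any $w$ with $f^{j+1}w=0$, the Leibniz rule gives
\[
f^{j+2}\,\Box\, w=(j+2)(j+1)\,e f^jw .
\]
So if $j$ is the largest integer with $f^jw\ne0$, then $f^{j+2}\Box w\ne0$.
But $[\Box,L]\subset L$, whence $L\Box\subset L$ and $f^m\Box^kv=0$ for all $k$.
The largest $j$ with $f^j\Box^kv\ne0$ is thus less than $m$, and increases strictly with $k$.
This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:pairs}
Let $S\subset\g^2$ be non-empty, closed and $G$-stable.
Assume that the two components of every conormal vector at a smooth point span an isotropic subspace.
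\begin{enumerate}
\item Some pair in $S$ generates a subalgebra containing a regular semisimple element of $\g$.
\item If no pair in $S$ generates $\g$, then every pair in $S$ lies in a proper parabolic subalgebra.
\end{enumerate}
\end{proposition}
\begin{proof}
For $z\in\g^2$ define $d_z:\g^2\to\g$ by $d_z(w)=[z_1,w_1]+[z_2,w_2]$.
The kernel of $d_z$ is $[\g,z]^\perp$, and its image is the orthogonal complement of the centraliser of $z$.

\smallskip\noindent{\em a). A normal form.}
By Luna's slice theorem \cite{Lu} we can write $z=z^0+z^+$ with the following properties.
The orbit $Gz^0$ is closed, and the connected stabiliser $C$ of $z^0$ is reductive.
The vector $z^+$ lies in a $C$-stable complement $N$ of $[\g,z^0]$, and $0\in\overline{Cz^+}$.
Let $\fk$ be the smallest algebraic subalgebra containing $z^0_1$ and $z^0_2$.
By Richardson \cite{Ri}, it is the Lie algebra of a reductive subgroup.
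Its centraliser is $\fc={\rm Lie}(C)$, and the form is non-degenerate on both $\fk$ and $\fc$.
Let $\pr$ be the orthogonal projection to $\fc$.

If $z^+\ne0$, grade $\g=\bigoplus_j\g_j$ by an optimal destabilising cocharacter of $C$ for $z^+$.
Let $z^m$ be the lowest non-zero component of $z^+$, of degree $m>0$.
The cocharacter is also optimal for $z^m$ \cite{RR}, so its parabolic subgroup contains the stabiliser of
$z^m$ \cite{Ke}. That is,
\begin{equation}\label{eq:kempf}
\xi\in\fc_j,\quad j<0,\quad[\xi,z^m]=0\quad\Longrightarrow\quad\xi=0 .
\end{equation}
If $z^+=0$, take the trivial grading, $m=1$ and $z^m=0$.
In both cases put $\fn=\g_{>0}$, and write $\g_0=\fk\oplus\fq$ with $\fq$ orthogonal to $\fk$.
Then $z\in(\fk+\fn)^2$ and $(\fk+\fn)^\perp=\fq+\fn$.

\smallskip\noindent{\em b). Conormal vectors.}
Connected reductive subgroups form countably many conjugacy classes, and hence so do the possible subalgebras
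$\mathfrak m=\fk+\fn$.
For each class, apply generic smoothness to the smooth strata of
$\{(a,z')\in G\times\mathfrak m^2: az'\in S\}$, mapping to $S$.
We find a dense set of smooth points $z\in S$ at which $T_zS\subset(\fk+\fn)^2+[\g,z]$.
Fix such a point. Every $w\in(\fq+\fn)^2$ with $d_zw=0$ is then conormal to $S$.

We claim that, for $j>m$,
\[
\g_j=d_{z^0}(\g_j^2)+d_{z^m}\big(\g_{j-m}^2\cap\ker d_{z^0}\big).
\]
Indeed, let $\xi\in\g_{-j}$ be orthogonal to the right hand side.
Then $\xi\in\fc$, and $[\xi,z^m]$ lies in $(\ker d_{z^0})^\perp=[\g,z^0]$.
It also lies in $N$, so it is zero, and $\xi=0$ by \eqref{eq:kempf}.
Descending induction on $j$ now shows that $d_z(\fn^2)$ contains $\g_{>m}$.
Hence it also contains $d_{z^0}(\g_m^2)=\g_m\cap\fc^\perp$.
It follows that each element of
\[
K=\{w\in\fq^2:\ d_{z^0}w=0,\ \pr(d_{z^m}w)=0\}
\]
becomes conormal after adding an element of $\fn^2$.
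This addition does not change the inner products of its components, so they span an isotropic subspace.

\smallskip\noindent{\em c). Vanishing of $\fq$.}
Put $\mathfrak r=\fq\cap\fc$, so that $\fc_0=(\fk\cap\fc)\oplus\mathfrak r$.
Here $\fk\cap\fc$ is the Lie algebra of a central torus of $C$, and $\mathfrak r$ is that of a reductive
subgroup.
The first equation defining $K$ imposes $\dim\fq-\dim\mathfrak r$ conditions, and the second at most
$\dim\fc_m$.
By Vinberg \cite{V}, the group with Lie algebra $\fc_0$ has an open orbit on $\fc_m$.
Since $\fk\cap\fc$ acts trivially, $\dim\fc_m\le\dim\mathfrak r$.
Therefore $\dim K\ge\dim\fq$.

The two projections of $K$ to $\fq$ are isotropic.
So both have dimension $\frac12\dim\fq$, and $K$ is their direct sum.
They are then orthogonal to each other, and hence equal. Writing $K=\mathfrak a\oplus\mathfrak a$, we have
\[
\mathfrak a=\{\xi\in\mathfrak r:\ [\xi,\pr z^m_1]=[\xi,\pr z^m_2]=0\}.
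\]
This is an algebraic subalgebra of $\mathfrak r$.
Being isotropic, it contains the Lie algebra of no non-trivial torus.
So it lies in the nilradical of a Borel subalgebra of $\mathfrak r$.
Thus either $\mathfrak a=0$ or $\dim\mathfrak a<\frac12\dim\mathfrak r$.
As $\dim\mathfrak a=\frac12\dim\fq$, we conclude that $\fq=0$.

\smallskip\noindent{\em d). Conclusion.}
The subalgebra $\mathfrak s$ generated by $z^0$ has algebraic hull $\g_0$, so it contains $[\g_0,\g_0]$.
Let $\ft\subset\g_0$ be a Cartan subalgebra.
If a root $\alpha$ of $\g$ vanished on $\mathfrak s\cap\ft$, then $[\g_0,\g_0]+\ker\alpha$ would be a proper
algebraic subalgebra of $\g_0$ containing $\mathfrak s$.
Hence $t(z^0)$ is regular semisimple for some Lie polynomial $t$, and so is $t(z)\in t(z^0)+\fn$.
This proves (1).

If the grading is trivial, then $z=z^0$ generates $\g$.
Otherwise $z$ lies in the proper parabolic subalgebra $\g_{\ge0}$.
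Lying in a proper parabolic subalgebra is a closed condition, so (2) follows.
\end{proof}

Let $\delta\in\CC[\g]^{\GG}$ be the discriminant, which is non-zero exactly at regular semisimple elements.

\begin{lemma}\label{lem:weight}
Let $L$ be a left ideal of $W$ which is stable under ${\rm Sp}(H)$ and contains $(\mu,\g)$.
If every pair in $S(L)$ lies in a proper parabolic subalgebra, then $L$ contains a power of $\delta(x_1)$.
\end{lemma}
\begin{proof}
Let $H'$ be the span of the $x_i$ and $y_i$ with $i\ge2$.
Let $W'$ be the Weyl algebra of $H'\ot\g$, and put $\mu'=\mu-\mu_1$.
The element $\delta(x_1)$ is central in $\CC[x_1]\ot W'$.
If the lemma fails, the localisation of this algebra at $\delta(x_1)$ has a simple module $M$, with a generator
$v$ killed by $L\cap(\CC[x_1]\ot W')$.
By Dixmier's lemma, $\CC[x_1]$ acts on $M$ through evaluation at a regular semisimple element $a$.
So $M$ is a simple $W'$-module. Let $\ft$ be the centraliser of $a$.

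If $F\in\CC[\g]^G$, then $\nabla F(x_1)$ commutes with $x_1$.
Hence $\sum_b(\nabla F(x_1),e^b)(\mu_1,e_b)$ is the zero vector field, and
$\sum_b(\nabla F(x_1),e^b)(\mu',e_b)\in L$.
The values $\nabla F(a)$ span $\ft$. Therefore
\begin{equation}\label{eq:weight0}
(\mu',\xi)\,v=0\qquad\text{for all }\xi\in\ft .
\end{equation}

Let $0\ne u\in H'$, and apply the hypothesis to the variables $x_1,u$.
The zero set of the annihilator of $v$ in $\CC[u]$ lies in the union of the proper parabolic subalgebras
containing $a$. These contain $\ft$, so there are finitely many of them.
The ideal of a parabolic subalgebra with nilradical $\fn$ is generated by $u\ot\fn$.
A power of the product of these ideals kills $v$.
So for one such $\fn$, the space $u\ot\fn$ kills a non-zero vector, and then it acts locally nilpotently on
the simple module $M$.

The space $H'$ is not a finite union of proper subspaces, so the same $\fn$ works for all $u$ in some basis of
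$H'$. The elements of $H'\ot\fn$ commute with each other, and hence this whole space acts locally nilpotently.
Choose a basis $\partial_k$ of it consisting of $\ft$-weight vectors, and let $w_k$ be the dual basis in
$H'\ot\fn^-$, where $\fn^-$ is the opposite nilradical.
As a module over the Weyl algebra they generate, $M$ is a direct sum of copies of the polynomial ring in the
$w_k$. Let $\xi\in\ft$ define a grading with $\fn=\g_{>0}$. Then
\[
(\mu',\xi)=\pm\sum_kc_k\big(w_k\partial_k+\tfrac12\big),\qquad c_k>0 .
\]
This operator is injective on $M$, contradicting \eqref{eq:weight0}.
\end{proof}

\subsection{Proof of Theorem \ref{FFT}}

For a finite dimensional subspace $E\subset\cW$ put
\[
J_E=\{a\in\cA: aE\subset\cA\},\qquad L_E=WJ_E+W(\mu,\g).
\]
Then $\cJ\subset J_E$, and $L_E$ is a $\GG$-stable left ideal.
If $1\in L_E$, projection to $\GG$-invariants gives $1\in\cW J_E$.
So it suffices to prove that $L_E=W$ for all ${\rm Sp}(H)$-stable $E$.

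Let $\mathfrak I$ be the ideal of those $f\in\CC[x_1,x_2,x_3]$ such that each $L_E$ contains a power of $f$.
Let $Y\subset\g^3$ be its zero set.
By Proposition \ref{prop:birational}, $\Delta\in\mathfrak I$.
The subgroup ${\rm GL}_3\subset{\rm Sp}(H)$ and the automorphisms of Lemma \ref{lem:trees}(1) permute the
ideals $L_E$. Thus $Y$ is stable under ${\rm GL}_3$, and under adding to one coordinate a Lie polynomial in the
other two.

Suppose that $(a_1,a_2,a_3)\in Y$ and that $a_2,a_3$ generate $\g$.
Then $(b_1,a_2,a_3)\in Y$ for all $b_1$.
The pair $b_1,a_3$ generates $\g$ when $b_1=a_2$, and hence for generic $b_1$.
So $(b_1,b_2,a_3)\in Y$ for generic $b_1$ and all $b_2$, which contradicts $\Delta\ne0$.
Therefore no two coordinates of a point of $Y$ generate $\g$.

Now let $E$ be ${\rm Sp}(H)$-stable.
The set $S(L_E)$ lies in the closure of the projection of $Y$.
Failure to generate is a closed condition, so no pair in $S(L_E)$ generates $\g$.
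By Lemma \ref{lem:conormal}, Proposition \ref{prop:pairs}(2) and Lemma \ref{lem:weight}, $L_E$ contains a
power of $\delta(x_1)$.
As $E$ is arbitrary, $\delta(x_1)\in\mathfrak I$.
Substituting $x_1+t(x_2,x_3)$ for $x_1$, and then scaling $x_1$ to zero, we get
$\delta(t(x_2,x_3))\in\mathfrak I$ for every Lie polynomial $t$.
So $\delta$ vanishes on the subalgebra generated by any pair in $S(L_E)$.
By Proposition \ref{prop:pairs}(1), $S(L_E)$ is empty, that is, $L_E=W$. \qed

\section{Diagrammatics at roots of unity of prime order}

Let $W_p$ be the form of $W$ over $\ZZ_p$, and let $\cW_p$ be its algebra of $\GG$-invariants.
By Seshadri's finiteness theorem \cite{Se} and symmetrisation, there is a finite set
$\mathcal G\subset\cW_\QQ$ which generates $\cW_p$ for all large $p$.

Put $R'=\ZZ_p[[\pi]]$ with $\pi^2=h$, and $\cO=\ZZ_p[\sqrt{\zeta-1}\,]$.
We also write $\pi$ and $h$ for their images in $\cO$ under $q\mapsto\zeta$.

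\subsection{Symbols of ribbon graphs}

Let $\tL\subset\cL\ot_RR'[\pi^{-1}]$ be the $R'$-algebra generated by the modules
$I_k=\pi^{-1}R'j_k(I)$. It contains $\cL$.
For $f\in I$, let $df\in\g$ be the differential at $1\in G$ of the reduction of $f$ modulo $h$.

\begin{lemma}\label{lem:symbol}
We have $\epsilon(\tL)\subset R'$. There is an equivariant isomorphism $\tL/\pi\tL\simeq W_p$ which sends
$\pi^{-1}j_k(f)$ to $[\gamma_k]\ot df$.
\end{lemma}
\begin{proof}
By (L2) and commutativity modulo $h$, commutators of elements of $j_k(I)$ and $j_l(I)$ lie in
$h\,j_l(\cF)j_k(\cF)$. As $\cF=R\oplus I$, this gives
\[
I_kI_l\subset I_lI_k+I_k+I_l+R' .
\]
By induction on length and on the number of inversions, $\tL$ is spanned by ordered products of elements of
the $I_k$. The map $\epsilon$ kills every such product except the empty one. This proves the first assertion.

The class of $\pi^{-1}j_k(f)$ modulo $\pi$ vanishes for $f\in I^2+hI$, so it depends only on $df$.
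By (L3) these classes satisfy the defining relations of $W_p$.
We obtain a surjection $W_p\to\tL/\pi\tL$.
A non-zero ideal of $W_p$ contains a non-zero scalar.
Since $\epsilon$ induces a $\ZZ_p$-linear map $\tL/\pi\tL\to\ZZ_p$ with $1\mapsto1$, the kernel is zero.
\end{proof}

We call the image of an element of $\tL$ in $W_p$ its \emph{symbol}.
Suppose that the reduction of $s\in\cL$ modulo $h$ vanishes to order $n\in\{1,2\}$ at the trivial
homomorphism. Then $s$ is a sum of an element of $h\cL$ and multiples of $n$-fold products of elements of the
$j_k(I)$. This gives the following rule.
\begin{itemize}
\item[$(*)$] The element $\pi^{-n}s$ lies in $\tL$. Its symbol is the degree $n$ Taylor term of the reduction
of $s$, up to an additive constant when $n=2$.
\end{itemize}
If $s$ depends equivariantly on a vector of $X$, the constant is an invariant linear form on $\g$, and so
vanishes.

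By $(*)$, mapping classes preserve $\tL$, and they act on $W_p$ through their action on $H$.
Also, if $\gamma$ is null-homologous, then $h^{-1}j_\gamma(I)\subset\tL$.
If $\gamma$ bounds the first handle, the symbol of $h^{-1}j_\gamma(f)$ is a fixed unit multiple of
$(\mu_1,df)$, plus a constant.
If $\gamma$ is the boundary of $\Sigma^\circ$, the same holds with $\mu$ in place of $\mu_1$.

Lift the Lie bracket to a trivalent vertex in $\mathscr T$.
Colour the core of the annulus by $X$, and join it to the base point by one edge and this vertex.
The resulting tadpole is a ${\rm U}$-map $\iota:X\to\cF$.
It takes values in $I$, because $\Hom_{\rm U}(X,R)=0$.
Its reduction sends $\xi$ to the function $a\mapsto{\rm tr}(\ad\xi\circ{\rm Ad}\,a)$, up to normalisation.
We normalise it so that $d\iota(\xi)=\xi$.

Let $\cS\subset\cL$ be the span of the closed ribbon graphs coloured in $\mathscr T$.
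If a combination $s$ of such graphs vanishes in $\cL$, then $\epsilon(s'ss'')=0$ for all graphs $s',s''$.
By (T1) and (T2), $Z(s)=0$.
Thus $Z$ defines an algebra homomorphism on $\cS\ot_RR'[\pi^{-1}]$. Put
\[
\tS=\big(\tL\cap(\cS\ot_RR'[\pi^{-1}])\big)^{\Gamma},\qquad \Lambda=Z(\tS)\subset\End(V).
\]

\begin{lemma}\label{lem:lattice}
The symbol induces an isomorphism $\tS/\pi\tS\simeq\cW_p$.
The $\cO$-algebra $\Lambda$ is a finitely generated $\cO$-module, and spans $\End_\Gamma(V)$.
\end{lemma}
\begin{proof}
Closed graphs are ${\rm U}$-invariant, so symbols of elements of $\tS$ lie in $\cW_p$.
The kernel of the symbol map on $\tS$ is $\pi\tS$ by definition.
An element of $\mathcal G$ is a combination of products of the variables $[\gamma_k]$, contracted with
invariant tensors.
Replace each variable by the tadpole $\pi^{-1}j_k\iota$, lift the tensors to coupons, and average over
$\Gamma$. This gives an element of $\tS$ with the required symbol.

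By (T1) and (T2), the linear forms $T\mapsto\langle v',Z(s')TZ(s'')v\rangle$, with $s',s''\in\cS$, span the
dual of $\End(V)$.
By Lemma \ref{lem:symbol} they take values in $\cO$ on $\Lambda$.
Finitely many of them therefore embed $\Lambda$ in a finite free $\cO$-module.
The last assertion follows from (T1) by averaging over $\Gamma$.
\end{proof}

\subsection{Separating twists}

Let $\cB\subset\End(V)$ be the $\overline{\QQ}_p$-algebra generated by the $t_\gamma$ with $\gamma$ separating.
For $n\ge0$, let $\cA_{p,n}\subset\cW_p$ be the set of symbols of those $s\in\tS$ for which
\[
Z(s)\in\cB+\pi^n\Lambda .
\]
It is a $\ZZ_p$-subalgebra.

\begin{lemma}\label{lem:idempotents}
Let $\gamma$ be separating. For every $\Gamma$-invariant function $F:P\to\cO$, the operator
$\sum_\lambda F(\lambda)e^\gamma_\lambda$ lies in $\Lambda$. In particular, $t_\gamma\in1+\pi\Lambda$.
\end{lemma}
\begin{proof}
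Represent $\gamma$ by a null-homologous based simple loop in $\Sigma^\circ$.
Take an invariant tensor in $\g^{\ot n}$, lift it to a coupon, and attach $n$ tadpoles $h^{-1}j_\gamma\iota$.
This gives an element of $\tL$ which is $h^{-n}$ times a closed graph in the annulus.
Modulo $h^2$, the operator $\mathscr R_{21}\mathscr R$ is $1+2h\sum_ae_a\ot e^a$.
So by (L1) and (T3), our element acts on $e^\gamma_\lambda V$ by a scalar in $\cO$.
Modulo $\pi$, this scalar is $2^n$ times the value of the corresponding central element of ${\rm U}(\g)$ on the
module of highest weight $\lambda$.

For large $p$, a fixed finite set of central elements separates the Weyl group orbits of the weights
$\lambda+\rho$ modulo $p$.
Distinct elements of $P$ give distinct orbits, since they lie in the root lattice and in one open alcove.
Hence our elements generate an $\cO$-algebra of functions on $P$ which maps onto $\mathbb F_p^P$.
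By Nakayama's lemma it is $\cO^P$. Now average over $\Gamma$.
\end{proof}

\begin{lemma}\label{lem:casimir}
For each $n$, we have $\Upsilon(x_1,y_1)\in\cA_{p,n}$ for large $p$.
\end{lemma}
\begin{proof}
Fix $m\ge n+3$, and let $\ell$ be the Taylor polynomial of the logarithm at $1$, of degree $m-1$.
The sum over all roots
\[
c=\sum_\alpha\ell(e^\alpha)^2
\]
is a $\Gamma$-invariant rational combination of characters.
For large $p$ we regard it as an element of $\cF$, by colouring the core of the annulus.
We have $\ell(q^k)\equiv k\,\ell(q)$ modulo $h^m$ for all $k\in\ZZ$.
So the scalar $c(\lambda)$ by which $c$ acts on a strand of colour $X_\lambda$ satisfies
\begin{equation}\label{eq:c}
c(\lambda)\equiv4\,\ell(q)^2\sum_\alpha(\alpha,\lambda+\rho)^2\pmod{h^m}.
\end{equation}
In particular, the counit of $c$ is divisible by $h^2$.

The Taylor expansion at $1$ of the reduction of $c$ begins with the Killing form.
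Let $c'\in I^2$ consist of two tadpoles joined by a lift of the corresponding tensor.
Then $c-c'\in I^3+h\cF$. Taking counits, we see that $c-c'\in I^3+hI+h^2R$.
Let $\gamma$ bound the first handle, and put $s=h^{-2}j_\gamma(c)$.
It follows that $s\in\tS$.
Its symbol is the sum of a unit multiple of $\Upsilon(x_1,y_1)$, a constant, and a term $(\mu_1,\xi)$.
The symbol is invariant, so $\xi=0$.

The sum in \eqref{eq:c} is a fixed multiple of $(\lambda,\lambda+2\rho)+(\rho,\rho)$, and $p\in h^m\cO$ for
large $p$. Hence the class of $c(\lambda)$ in $\cO/h^m\cO$ depends only on the eigenvalue
$\zeta^{(\lambda,\lambda+2\rho)}$ of $t_\gamma$.
Thus $Z(s)$ is a polynomial in $t_\gamma$ plus $h^{m-2}\sum_\lambda F(\lambda)e^\gamma_\lambda$, for some
$\Gamma$-invariant $F:P\to\cO$.
Lemma \ref{lem:idempotents} completes the proof.
\end{proof}

\begin{proposition}\label{prop:approx}
For every $a\in\cA_\QQ$ and every $n$, we have $a\in\cA_{p,n}$ for large $p$.
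\end{proposition}
\begin{proof}
The elements of $\cW_\QQ$ with this property form a unital $\QQ$-subalgebra $\cA'$.
It contains $\Upsilon(x_1,y_1)$ by Lemma \ref{lem:casimir}. We check the other three conditions defining $\cA$.

\smallskip\noindent{\em a). The ideal $\cJ$.}
An element of $\cJ$ has the form $\sum_aw(e^a)(\mu,e_a)$, for an equivariant linear map $w:\g\to W$.
Lift it to $\tS$ as in Lemma \ref{lem:lattice}, using a tadpole around the boundary of $\Sigma^\circ$ for the
last factor. In $\Sigma$ this tadpole is contractible, and so evaluates to zero.
The lift is therefore killed by $Z$, and $\cJ_\QQ\subset\cA'$.

\smallskip\noindent{\em b). Commutators with $\Phi$.}
Each $Z(\phi)$ normalises both $\cB$ and $\Lambda$.
Hence $\cA'$ is stable under ${\rm Sp}(2g,\ZZ)$.
This group is Zariski dense in ${\rm Sp}(H)$, and acts locally finitely on $\cW$.
So $\cA'$ is stable under $\mathfrak{sp}(H)$.

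\smallskip\noindent{\em c). Commutators with $\Psi$.}
Let $\phi$ be a mapping class of $\Sigma^\circ$ acting trivially on $H$.
Then $\pi^{-1}(\phi-1)$ preserves $\tL$ and $\tS$, and induces a derivation $D_\phi$ of $W_p$.
Since $Z(\phi)$ normalises $\cB$ and $\Lambda$, we have $D_\phi(\cA_{p,n+1})\subset\cA_{p,n}$.

The element $D_\phi([\gamma_k]\ot\xi)$ is the symbol of $h^{-1}(j_{\phi\gamma_k}-j_k)\iota(\xi)$.
By $(*)$ it equals $(\tau_\phi[\gamma_k],\xi)$.
Here $\tau_\phi[\gamma_k]\in\wedge^2H$ is the class of the product of commutators
$\phi(\gamma_k)\gamma_k^{-1}$, and $u\wedge v$ is read as $[u,v]$.
By Johnson's theorem \cite{J}, the maps $\tau_\phi$ span the same rational vector space as the maps
\[
z\longmapsto\omega(u,z)\,v\wedge w+\omega(v,z)\,w\wedge u+\omega(w,z)\,u\wedge v,\qquad u,v,w\in H.
\]
The derivation corresponding to this map is $\ad\Psi(u,v,w)$.
So $\cA'$ is stable under these derivations, and $\cA'\supset\cA_\QQ$.
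\end{proof}

\section{Images of quantum representations}

\subsection{The commutant}

\begin{theorem}\label{thm:commutant}
Let $\g$ be a direct sum of copies of a simple Lie algebra, and let $g\ge3$.
There is a number $p_0=p_0(\g,g)$ such that, for all primes $p\ge p_0$ and all primitive $p$-th roots of unity
$\zeta$, the commutant of the Johnson kernel in $\End(V)$ is the linear span of $\Gamma$.
\end{theorem}
\begin{proof}
For each of the finitely many $f\in\mathcal G$, choose rational elements $a_i,r_i$ as in Theorem \ref{FFT}.
Take $p$ so large that all the $r_i$ lie in $\cW_p$, and all the $a_i$ and $a_if$ lie in $\cA_{p,1}$.
This is possible by Proposition \ref{prop:approx}.

Let $T\in\End(V)$ commute with $\cB$.
Let $M$ be the $\Lambda$-bimodule generated by the commutators $[T,b]$ with $b\in\Lambda$.
By Lemma \ref{lem:lattice}, $M$ is a finitely generated $\cO$-module, and $M/\pi M$ is a $\cW_p$-bimodule.
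The map $s\mapsto[T,Z(s)]$ induces a derivation
\[
D:\cW_p\longrightarrow M/\pi M,
\]
whose image generates this bimodule.
If $Z(s)\in\cB+\pi\Lambda$, then $[T,Z(s)]\in\pi M$. So $D$ vanishes on $\cA_{p,1}$.
For $f\in\mathcal G$ we obtain
\[
D(f)=\sum_ir_ia_iD(f)=\sum_ir_i\big(D(a_if)-D(a_i)f\big)=0 .
\]
Hence $D=0$, so $M=\pi M$, and $M=0$ by Nakayama's lemma.
Thus $T$ commutes with $\Lambda$, and therefore with $\End_\Gamma(V)$.
By the double commutant theorem, $T$ lies in the span of $\Gamma$.
\end{proof}

\subsection{Irreducibility and density}

Now let $\g$ be simple. Write
\[
V=\bigoplus_\sigma\sigma\ot V_\sigma,
\]
where $\sigma$ runs through the irreducible representations of $\Gamma$.
Colouring the cores of the $g$ handles of a handlebody embeds the permutation representation on $P^g$ in $V$.
For large $p$ this set has at least two free orbits, so $\dim V_\sigma\ge2$ for all $\sigma$.

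\begin{theorem}\label{thm:density}
Let $\g$ be simple, $g\ge3$, and let $\zeta$ have large prime order.
The $V_\sigma$ are irreducible and pairwise inequivalent projective representations of $\cK$, and hence of the
mapping class group. The image of $\cK$ is Zariski dense in $\prod_\sigma{\rm PGL}(V_\sigma)$.
\end{theorem}
\begin{proof}
Let $K\subset{\rm GL}(V)$ be the group generated by the $t_\gamma$ with $\gamma$ separating.
It is normalised by every $Z(\phi)$.
By (T4) and Clifford's theorem, $V$ is a completely reducible $K$-module.
So the Zariski closure of $K$ is reductive, and all tensor constructions on $V$ are completely reducible.
By Theorem \ref{thm:commutant}, each $V_\sigma$ is irreducible.

The Lie algebra $\g\oplus\g$ has quantum representation $V\ot V$.
Its diagram automorphisms are generated by $\Gamma\times\Gamma$ and the flip.
Theorem \ref{thm:commutant} for $\g\oplus\g$ therefore gives
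\begin{equation}\label{eq:moments}
\dim\End_K(V_\sigma\ot V_\sigma)=2,\qquad
\dim\End_K(V_\sigma\ot V_\tau)=1\quad(\sigma\ne\tau).
\end{equation}
The first number equals $\dim\End_K(V_\sigma\ot V_\sigma^*)$.
Hence $\mathfrak{sl}(V_\sigma)$ is an irreducible $K$-module.
The Lie algebra of the closure of $K$ in ${\rm PGL}(V_\sigma)$ is a submodule of it.
So this closure is either finite or the whole group.

Suppose it is finite. By Lemma \ref{lem:idempotents}, $K$ lies in the pro-$p$ group $1+\pi\Lambda$.
Its image in ${\rm PGL}(V_\sigma)$ is then a finite $p$-group.
Irreducible projective representations of such a group have $p$-power dimension.
With $n=\dim V_\sigma\ge2$, both $n$ and $n^2-1$ would be powers of $p$, which is impossible.
Thus $K$ is dense in each factor.

Let $\sigma\ne\tau$. If $K$ is not dense in ${\rm PGL}(V_\sigma)\times{\rm PGL}(V_\tau)$, then by Goursat's
lemma $V_\tau$ is projectively equivalent to $V_\sigma$ or to its dual.
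In either case $V_\sigma\ot V_\tau$ is reducible, contrary to \eqref{eq:moments}.
Finally, a subgroup of a finite product of perfect groups which maps onto every pair of factors is the whole
product. This completes the proof.
\end{proof}

\begin{corollary}
Retain the hypotheses of Theorem \ref{thm:density}.
Every term of the Johnson filtration of the mapping class group has Zariski dense image in
$\prod_\sigma{\rm PGL}(V_\sigma)$.
If the modular category is unitary, the image is dense in $\prod_\sigma{\rm PU}(V_\sigma)$ for the usual
topology.
\end{corollary}
\begin{proof}
Each term of the filtration contains a term of the lower central series of $\cK$, and the product is a perfect
group. A Zariski dense subgroup of a compact form is dense in it.
\end{proof}

\subsection{Comments}

For simply laced $\g$ and $\zeta^2=e^{2\pi i/p}$, our category is the root lattice part of the unitary
Wess--Zumino--Witten category at level $p-h^\vee$, where $h^\vee$ is the dual Coxeter number.
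The unitary statement above thus applies to ${\rm PSU}(n)$ and to types $D$ and $E$.
For the other types the Wess--Zumino--Witten categories require roots of unity whose order is divisible by $2$
or $3$, and these are outside our setting.

The assumption $g\ge3$ is used in Lemma \ref{lem:trees}, which needs three handles.
The primality of the order is used in Lemmas \ref{lem:idempotents} and \ref{lem:casimir}.
The bound $p_0$ depends on the denominators in finitely many instances of Theorem \ref{FFT}.
We do not know whether it can be chosen independently of the genus.

\end{document}
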